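\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Pf}{\noindent{\em Proof}:~}
\newcommand{\Rem}{\medskip\noindent{\bf Remark:}\ }
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}
\title[Cylindrical Singularities Have No Gaps]
{Cylindrical Singularities of the Equation $\Delta u=\frac1u$ Have No Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
{\footnotesize We study the singular set $\{u=0\}$ of a Lipschitz solution of
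$\Delta u=1/u$ in $\R^n$. If one blow-up at a singular point is the distance to
a plane of codimension two, we prove that near this point the singular set is a
real analytic manifold of codimension two. No stability, symmetry or ``no gap''
hypothesis is made: gaps are ruled out by the instability of the cone. Hence
every singular set is an analytic $(n-2)$-manifold together with a closed set of
dimension at most $n-3$, and in $\R^3$ it is never a Cantor set.}

\section{Introduction}

A minimal hypersurface of the form $\{|\xi|=u(X)\}$ in $\R^n\times\R^{m+1}$ is
described by one quasilinear equation for $u$, and its singularities are the
zeros of $u$. Fouladgar and Simon \cite{FS} showed that limits of positive
solutions are locally Lipschitz, with zero set of dimension at most $n-2$.
Meadows \cite{Me} studied the semilinear model
\begin{equation}\label{eq}
\Delta u=\frac1u
\end{equation}
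as a way of learning which singularities can occur. For both equations, a basic
question is whether the singular set can have gaps or fractional dimension. We
answer this for \eqref{eq} in the top dimension.

A {\em solution} will be a locally Lipschitz function $u\ge0$ on an open subset
of $\R^n$, with $1/u\in L^1_{loc}$, which satisfies \eqref{eq} in the sense of
distributions. Its singular set is $\sing u=\{u=0\}$. We take $n\ge3$ and write
$X=(x,y)\in\R^2\times\R^\ell$. The simplest singular solution is $|x|$. A
singular point $p$ is {\em cylindrical} if some sequence
$u(p+\rho_jX)/\rho_j$, $\rho_j\to0$, converges to a rotation of $|x|$.

For $\Delta u=u^{-p}$ with $p>1$, in the corresponding class of
$C^{2/(p+1)}$ stationary solutions, D\'avila, Wang and Wei \cite{DWW} proved
that the singular set has dimension at most $n-2$, and Wang and Zhang \cite{WZ}
proved that it is rectifiable. Rectifiability still allows arbitrary closed
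subsets of a plane. For minimal submanifolds near an integrable cylindrical
cone, Simon \cite{S1} proved that the singular set is a $C^{1,\alpha}$ manifold
{\em provided it has no gaps}, and Halavati and Spolaor \cite{HS2} have improved
this to analyticity; see also Mazzeo and Parker \cite{MP}. The proviso cannot be
dropped in general. Sz\'ekelyhidi \cite{Sz} found isolated singularities with
cylindrical tangent cones, and in smooth metrics the singular set can be any
closed subset of the axis \cite{S2,Liu}; see also \cite{HS1}. These examples
are all built on stable cones.

The cone $|x|$ in $\R^2$ is unstable \cite{Me}, and we show that this forbids
gaps. There is no topological obstruction, since the cone is a limit of smooth
radial solutions. At infinity these behave like $r+\re(ar^{i})$, where $r=|x|$,
and by scaling $a=c\,u(0)^{1-i}$ lies on a logarithmic spiral. If the neck size
depends on $y$, the spiral forces
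\[
\im(\bar a\nabla a)+\tfrac12\nabla|a|^2=0 .
\]
We prove a weak form of this identity for arbitrary solutions. It adds a strictly
positive term to Almgren's frequency formula, and this term prevents a neck from
closing up at a cylindrical point. The conclusion resembles the theorem of Matano
and Merle \cite{MM} on radial type II blow-up, which is proved quite
differently.

The main difficulty is that the neck could be smaller than every power of the
distance to the point, while the axis is curved. We therefore approximate $u$,
with ever greater accuracy on a fixed ball, by functions which have no gaps.
Sections~\ref{sapprox} and \ref{sholo} describe these functions.
Sections~\ref{sblow} and \ref{sliou} derive the identity above and its
consequences, and Sections~\ref{sgrowth} and \ref{smain} improve the
approximation. In the main results, which follow, $\Theta$ is the density defined
in Section~\ref{sbasic}, and $\Theta_0$ is the density of $|x|$ on its axis.

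\begin{thm}\label{main}
Given $n$ and $\Lambda$ there are $\eps,\rho>0$ with the following property. Let
$u$ be a solution on $B_1$ with Lipschitz constant at most $\Lambda$, with
$\sup|u-|x||\le\eps$ and $\Theta(0)\ge\Theta_0$. Then
$\Gamma=\sing u\cap B_\rho$ is a real analytic submanifold of dimension $n-2$,
and $u=d\,(1+O(d^{1/2}))$ near $\Gamma$, where $d=\dist(\cdot,\sing u)$.
\end{thm}

\begin{thm}\label{structure}
The cylindrical points of any solution form a relatively open subset of
$\sing u$, which is a real analytic submanifold of dimension $n-2$. The remaining
singular points form a relatively closed set of Hausdorff dimension at most
$n-3$, which is countable if $n=3$.
\end{thm}

\begin{corollary}\label{cantor}
An isolated singularity is never cylindrical, and
$\dim_{\mathcal H}\sing u$ never lies strictly between $n-3$ and $n-2$. In
$\R^3$ the singular set is a countable union of points and analytic arcs.
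\end{corollary}

\section{Basic Facts}\label{sbasic}

Constants may depend on $n$ and on the Lipschitz bound $\Lambda$. Testing
\eqref{eq} with a cutoff function gives
\begin{equation}\label{mass}
\int_{B_\rho}\frac1u\le C\rho^{n-1}
\end{equation}
on interior balls. Since $1/u$ is integrable, $|\{u<t\}|=o(t)$ locally. The
cutoff $\chi(u/t)$ therefore shows that bounded vector fields may be integrated
by parts across $\{u=0\}$. As $\log u\in W^{1,1}_{loc}$, we get
\begin{equation}\label{stat}
\int\Big(\tfrac12|\nabla u|^2+\log u\Big)\dv Z-\nabla Z(\nabla u,\nabla u)=0
\end{equation}
for compactly supported $Z$. The same cutoff and Fatou's lemma show that a
uniform limit of $\Lambda$-Lipschitz solutions is a solution. The convergence
holds in $H^1_{loc}$, because $\Delta u^2=2|\nabla u|^2+2$, and the logarithms
converge in $L^1_{loc}$ by \eqref{mass}.

By \eqref{stat}, the energy of Weiss type \cite{We,DWW}
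\[
W_u(\rho)=\rho^{-n}\int_{B_\rho}\Big(\tfrac12|\nabla u|^2+\log\frac u\rho\Big)
-\tfrac12\rho^{-n-1}\int_{\pa B_\rho}u^2
\]
has derivative $\rho^{-n-2}\int_{\pa B_\rho}(X\cdot\nabla u-u)^2$. The density
at the center is $\Theta=W_u(0+)$. It is upper semicontinuous, and it is finite
exactly on $\sing u$. Blow-ups at singular points are homogeneous of degree one.

\begin{lemma}\label{plane}
Let $U$ be a Lipschitz solution on $\R^2$. Suppose that either $U$ is homogeneous
of degree one, or $\int_{B_R}(U-|x|)^2=O(R^{2-2\beta})$ as $R\to\infty$ for some
$\beta>0$. Then $U=|x|$.
\end{lemma}

\Pf
If $U=r\phi(\theta)$, then $\phi''+\phi=1/\phi$, and $\phi>0$ by conservation of
energy. The functions $\phi'$ and $(\phi^2)'$ have the same zeros. They solve
$f''+(1+\phi^{-2})f=0$ and $f''+(4-2\phi^{-2})f=0$ respectively. By Sturm
comparison a nonconstant $\phi$ has least period in $(\pi,2\pi)$, which is
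impossible.

In the second case we may take $\beta$ small. For $w=U-r$, the Lipschitz bound
and interior estimates give $w=O(r^{-\beta})$. In the variable $t=\log r$,
\begin{equation}\label{cyl}
w_{tt}+w_{\theta\theta}+w=w^2/U .
\end{equation}
Decaying solutions of the homogeneous equation are $O(e^{-\sqrt3t})$, so
$|w|+r|\nabla w|=O(r^{-1-\beta})$. We now use an argument of Lions \cite{Li}. Let
$V(t)=|\{U<t\}|$ and $I(t)=\int_{\{U<t\}}1/U=\int_{\{U=t\}}|\nabla U|$. The
coarea formula and the Cauchy--Schwarz and isoperimetric inequalities give
$II'\ge4\pi V/t$ for almost every $t$. Hence, by \eqref{stat} with $Z=x$,
\[
I(t)^2\ge8\pi\int_{\{U<t\}}\log\frac tU=2\pi\int_{\{U=t\}}|\nabla U|^2\,x\cdot\nu .
\]
Both sides are $4\pi^2t^2+o(1)$, so equality holds throughout. Thus the large
level sets are circles on which $|\nabla U|$ is constant, and $w$ is radial near
infinity. Now \eqref{cyl} gives $w=0$ near infinity, and then everywhere by
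analyticity. \qed

\section{Approximate Solutions without Gaps}\label{sapprox}

The linearization of \eqref{eq} at $|x|$ is $L=\Delta+r^{-2}$. On the mode
$e^{ij\theta}$ its exponents at $r=0$ are $\pm\nu$, where $\nu^2=j^2-1$. Let
$z=(r,y)\in\R^{\ell+1}_+$. For functions of $(r,\theta,y)$ define
\begin{gather*}
Jv=\Big(\nabla_zv,\ \nabla_zv_\theta,\ \frac{v+v_{\theta\theta}}r,\ r\nabla_z^2v\Big),\\
\|F\|_{\cY}=\sum_{|\alpha|\le2n}\|\pa_y^\alpha F\|_{H^1(dz;\,H^1(S^1))},\qquad
\|v\|_{\cX}=\|v\|_{\cY}+\|Jv\|_{\cY}.
\end{gather*}
Similar norms of H\"older type are used in \cite{HS2}. On a box
$Q_\rho(y_0)=\{0<r<\rho,\ |y-y_0|<\rho\}$ we always compute these norms after
rescaling to $Q_1=Q_1(0)$, by $F(\rho\,\cdot)$ and $v(\rho\,\cdot)/\rho$. By the
Sobolev inequality in $r$ and in $y$ separately, $\cY$ is an algebra. Its
elements and their $y$-derivatives of order at most $n$ are $C^{1/2}$ in $z$,
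with values in $H^1(S^1)$, and
\begin{equation}\label{holder}
\|F-F(0,\cdot,y_0)\|_{\cY(Q_\rho(y_0))}\le C\rho^{1/2}\|F\|_{\cY(Q_1)} .
\end{equation}

Let $v$ be real with $\|Jv\|_\cY$ small, and put $h=r+v$ and
$e_\theta=(\cos\theta,\sin\theta)$. At $r=0$ we have $v=b(y)\cdot e_\theta$ and
$r\nabla_z^2v=0$. For each $y$, the functions $h(r,\cdot,y)$ are the support
functions of nested convex curves shrinking to $b(y)$. Define $u_v$ by
\[
u_v(he_\theta+h_\theta e_\theta^\perp,\ y)=r .
\]
It vanishes exactly on its {\em axis} $\Gamma_v=\{(b(y),y)\}$, and
$\nabla u_v=(e_\theta,-h_y)/h_r$. One more differentiation gives
$\Delta u_v-1/u_v=-\cF(v)/(rh_r)$, where
\begin{multline*}
\cF(v)=h_r-\frac{r}{h+h_{\theta\theta}}\Big(1+\frac{h_{\theta r}^2}{h_r^2}
+\Big|h_{\theta y}-\frac{h_{\theta r}}{h_r}h_y\Big|^2\Big)\\
+r\Big(\frac{1+|h_y|^2}{h_r^2}h_{rr}-\frac{2h_y\cdot h_{ry}}{h_r}+\Delta_yh\Big).
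\end{multline*}
Thus $\cF(v)=rLv+N(Jv)$, where $N$ is analytic and vanishes to second order at
zero.

The linear theory rests on a model problem of the kind familiar for edge
operators \cite{Ma}. Let $Pv=rv''+v'-\nu^2v/r-\tau^2rv$ on $(0,\infty)$. As the
norm of $v$ we take the $H^1$ norm of
$\big((1+|j|)v,\ (1+|j|)v',\ \nu^2v/r,\ rv,\ rv',\ rv''\big)$.

\begin{lemma}\label{ode}
For $j\ne0$, $P$ is an isomorphism onto $H^1(0,\infty)$. For $j=0$ the same is
true of $(v,c)\mapsto Pv-ce^{-\tau r}$, $c\in\mathbb C$. The bounds are uniform
in $j$, and for $\tau$ in compact subsets of $\{\re\tau>0\}$.
\end{lemma}

\Pf
Consider $Pv=F$. Since $\nu^2\ne1$, we can subtract a multiple of $re^{-r}$ from
$v$ so that $F(0)=0$, and then $F/r\in L^2$. For fixed $j$, use variation of
constants with $I_\nu(\tau r)$ and $K_\nu(\tau r)$. At infinity only $K_\nu$ has
finite norm. Near zero, since $\re\nu\ne3/2$, Hardy's inequality gives a
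particular solution with $v/r^2,v'/r,v''\in L^2$. For $j\ne0$, $I_\nu$ has finite
norm near zero and $K_\nu$ does not, so $P$ is invertible. For $j=0$ no
homogeneous solution has finite norm there. Then $P$ is injective with range
$\{\int K_i(\tau r)F\,dr=0\}$, and
$\int_0^\infty K_i(\tau r)e^{-\tau r}dr=\pi/(\tau\sinh\pi)\ne0$.

For large $j$, multiply by $e^{-i\arg\tau}r^k\bar v$, $k=1,-1,-3$, and take real
parts:
\[
\int\big(|v'|^2+(1+\nu^2r^{-2})|v|^2\big)r^{k+1}\le C\int|F||v|r^k .
\]
The cases $k=\pm1$ give the $L^2$ part of the norm. The case $k=-3$ bounds
$\nu^2v/r^2$ and $v'/r$, and hence $v''$, in $L^2$. The rest follows by applying
the cases $k=\pm1$ to $Pv'=F'-v''-\nu^2v/r^2+\tau^2v$. \qed

\medskip
So there is one obstruction for each frequency in $y$. We absorb it with a
{\em harmonic} function $g$, by which we always mean a function of $z$ alone
with $\Delta_zg=0$. Interior subdomains below are allowed to meet $\{r=0\}$.

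\begin{lemma}\label{linear}
Let $\Omega'$ be an interior subdomain of $\Omega\subset Q_1$.
\begin{enumerate}
\item If $\|\mathcal A\|_\cY$ is small, then
\[
\|\delta\|_{\cX(\Omega')}\le C\|rL\delta+\mathcal A\cdot J\delta\|_{\cY(\Omega)}
+C\|\delta\|_{L^2(\Omega;\,dz\,d\theta)} .
\]
\item If $\|Jv\|_{\cY(\Omega)}$ is small, there is $\bar v$ such that
$g=\cF(\bar v)$ is harmonic in $\Omega'$ and
$\|\bar v-v\|_{\cX}\le C\|\cF(v)\|_{\cY(\Omega)}$.
\end{enumerate}
\end{lemma}

\Pf
Expand in Fourier series in $\theta$, and in $y$ on a large cube with
antiperiodic boundary conditions, so that all frequencies have $|\xi|\ge c$.
Rescale $r$ by $|\xi|$. By Lemma~\ref{ode} and Plancherel's theorem, every
$F\in\cY$ is uniquely $rL\delta-g$, with $g$ harmonic and
$\|\delta\|_\cX+\|g\|_\cY\le C\|F\|_\cY$. This proves (1) for compactly supported
$\delta$. For a cutoff $\chi$, the difference $J(\chi\delta)-\chi J\delta$
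involves only $\delta$, $\delta_\theta$ and $r\nabla_z\delta$. Their $\cY$ norms
interpolate between the $\cX$ and $L^2$ norms of $\delta$, so (1) follows by the
usual absorption on nested domains. For (2), put $\bar v=v+\delta$ and solve
\[
rL\delta-g=-\chi\big(\cF(v)+N(Jv+J\delta)-N(Jv)\big)
\]
by contraction. \qed

\medskip
We now measure how well $u_v$ approximates a solution $u$. Let
$T=\nabla_y+\nabla b\cdot\nabla_x$ be the derivative along the axis. For
$Q=Q_\rho(y_0)$ put
\begin{gather*}
D(v,Q)^2=\rho^{-n}\int_{\{u_v<\rho,\ |y-y_0|<\rho\}}
\rho^{-2}(u-u_v)^2+|T(u-u_v)|^2,\\
E(v,Q)=D(v,Q)+\|\cF(v)\|_{\cY(Q)} .
\end{gather*}

\begin{lemma}\label{compare}
Let $Q'$ be an interior box of $Q=Q_1$, let $\sigma>0$, and put
$E_i=E(v_i,Q)$. If $\|Jv_i\|_\cY$, $\|v_1-v_2\|_\cX$ and $E_i$ are small enough,
then:
\begin{enumerate}
\item $E(v_2,Q')\le C(E_1+\|v_1-v_2\|_{\cX(Q)})$.
\item On $Q'\cap\{r>\sigma\}$ we have $u=u_{\hat v}$, where
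$\|\hat v-v_1\|_\cX\le C_\sigma E_1$.
\item $\|v_1-v_2\|_{\cX(Q')}\le C\sigma^{1/2}\|v_1-v_2\|_{\cX(Q)}+C_\sigma(E_1+E_2)$.
\end{enumerate}
\end{lemma}

\Pf
Both $u_v$ and $Tu_v=(\nabla b\cdot e_\theta-v_y)/h_r$ are Lipschitz in $x$. So,
pointwise,
\begin{equation}\label{pointwise}
|u_{v_1}-u_{v_2}|+|T_1(u-u_{v_1})-T_2(u-u_{v_2})|\le C\|v_1-v_2\|_\cX ,
\end{equation}
which gives (1). Away from the axis $u$ is positive, and hence smoothly close to
a translate of $|x|$. Its level curves are convex and define $\hat v$. Interior
estimates give $|u-u_{v_1}|\le C_\sigma E_1$, and so
$|\hat v-v_1|\le C_\sigma E_1$. Now (2) follows from Lemma~\ref{linear}(1). So
does (3), on splitting the $L^2$ norm at $r=\sigma$. \qed

\section{Holomorphic Extension along the Axis}\label{sholo}

We need analyticity in $y$ with a nearly sharp radius; compare \cite{MP}. We
combine complex deformation, as in \cite{AC}, with Cauchy majorants.

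\begin{lemma}\label{holo}
Let $\psi(z)$ be smooth, radial and compactly supported in $\{|z|<1\}$, with
$\max|\nabla\psi|<1$. Let $e\in\R^\ell$ be a unit vector. If $g=\cF(v)$ is
harmonic in $Q_1$ and $\|Jv\|_\cY\le\eps(\psi)$, then
\[
(U,G)(\zeta)=(v,g)(z+\zeta\psi(z)e)
\]
extends holomorphically from $[-1,1]$ to $|\zeta|\le1$, with values in
$\cX\times\cY$, and $\|G\|_\cY\le C\|Jv\|_\cY$. For two such functions $v_1,v_2$
the extensions differ by at most $C\|v_1-v_2\|_\cX$.
\end{lemma}

\Pf
The substitution replaces $\nabla_z$ by
$\nabla^\zeta=\nabla_z-\zeta(1+\zeta\psi_e)^{-1}\nabla\psi\,\pa_e$. The equations
become
\begin{equation}\label{system}
rL^\zeta U-G=-N(J^\zeta U),\qquad\Delta^\zeta G=0 .
\end{equation}
For $|\zeta|\le1$, the symbol $q(\xi)$ of $-\Delta^\zeta$ is a nonzero multiple of
the bilinear square of $\xi+\zeta(\psi_e\xi-\xi_e\nabla\psi)$. The real vector in
parentheses is shorter than $\xi$. So this square has the form
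$|\xi|^2(1+ce^{i\phi})(1+ce^{-i\phi})$ with $|c|<1$, and it does not vanish. The
same argument with one more variable shows that $q(\xi)\notin(-\infty,0]$.

We claim that compactly supported pairs satisfy
\begin{equation}\label{apriori}
\|U\|_\cX+\|G\|_\cY\le C\big(\|rL^\zeta U-G\|_\cY+\|\Delta^\zeta G\|_{\cY^-}
+\|(U,G)\|_{L^2}\big),
\end{equation}
where $\cY^-$ is defined like $\cY$, with $H^{-1}(dz)$ in place of $H^1(dz)$.
First omit the derivatives $\pa_y^\alpha$ from the norms, and freeze the
coefficients. At points with $r>0$ the system is elliptic. At $r=0$ we have
$\psi_r=0$, and Fourier expansion gives $P$ with $\tau^2=q(\xi)$. The function $G$
is the solution with zero boundary value plus $ce^{-\tau r}$, so Lemma~\ref{ode}
applies. A partition of unity and interpolation give the estimate in this case.
Differentiating in $y$ then gives \eqref{apriori} by induction.

Suppose we have a small solution of \eqref{system} at $\zeta_0$. It is smooth in
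$y$, by \eqref{apriori} and difference quotients. Define a formal series
$\sum(U_k,G_k)(\zeta-\zeta_0)^k$ by the transport equation
\[
\pa_\zeta(U,G)=\psi(1+\zeta\psi_e)^{-1}\pa_e(U,G).
\]
The transport operator commutes with $\nabla^\zeta$, so the series solves
\eqref{system} formally. For $k\ge1$ its coefficients are supported in the support
of $\psi$. Let $n_k$ be their norms, let $n_0=\|JU_0\|_\cY+\|G_0\|_\cY$, and let
$n(t)$ be a partial sum of $\sum n_kt^k$. Apply \eqref{apriori} to each
coefficient, and use the transport equation to bound its $L^2$ norm by earlier
ones. For small $t$ this gives
\[
n(t)\le n_0+Ct\,n(t)+Cn(t)^2 .
\]
By continuity $n(t)\le2n_0$ for $t\le c$, where $c$ is independent of $\zeta_0$.
For the difference of two solutions the same inequality is linear, with small
coefficients. A bounded number of such steps along radii covers the disc. \qed

\medskip
Fix a small $\eta>0$, to be specified in Section~\ref{sgrowth}. For
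$Q=Q_\rho(y_0)$ let $Q^+=Q_{(1+4\eta)\rho}(y_0)$. Given $v$ on $Q^+$ with
$\|Jv\|_\cY$ small, let $\bar v_Q$ and $g_Q$ be given by Lemma~\ref{linear}(2) on
$Q_{(1+3\eta)\rho}(y_0)$. Let $\chi_Q$ be a cutoff equal to one on the half ball
of radius $(1+2\eta)\rho$ about $(0,y_0)$, and supported in that of radius
$(1+3\eta)\rho$. The kernel
\[
\cK(r,y)=r^i(r^2+|y|^2)^{-\ell/2-i}
\]
is the Kelvin transform of $r^i$, so $L\cK=0$. For $F=F(z)$ write
$\cK[F](y)=\int\cK(r,y-\tilde y)F(r,\tilde y)\,dr\,d\tilde y$. By Green's formula,
\begin{equation}\label{green}
\cK[rL\delta]=0\quad\text{for compactly supported }\delta=\delta(z)\in\cX .
\end{equation}
We record the obstruction in three functions of $y$:
\[
f_Q^0=\cK[\chi_Qg_Q],\qquad f_Q^1=g_Q(0,\cdot),\qquad f_Q^2=\pa_rg_Q(0,\cdot).
\]

\begin{lemma}\label{obstruction}
For each unit vector $e$, $f_Q^k(y_0+\zeta e)$ extends holomorphically to the disc
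$|\zeta|\le\rho$, where it is bounded by $C\rho^{1-k}$. For real $\zeta$ it is
bounded by $C\rho^{1-k}\|\cF(v)\|_{\cY(Q^+)}$. The latter bound also holds for
$f_Q^k-f_{Q'}^k$ on the whole disc of $Q'$, if $Q'$ is a box of comparable size,
centered on the same line, with $Q'^+\subset Q$.
\end{lemma}

\Pf
Take $Q=Q_1$. Use Lemma~\ref{holo}, rescaled, with $\psi(0)=1$ and $\psi$
supported in $\{|z|<1+2\eta\}$. Then $f^1$ and $f^2$ are the values of $G(\zeta)$
and $\pa_rG(\zeta)$ at $z=0$. The second is controlled because
$\Delta^\zeta G=0$ expresses $G_{rr}$ by terms with at most one $r$-derivative.
Changing variables in the integral gives
\[
f^0_Q(\zeta e)=\int r^i\big[(z+\zeta(\psi(z)-1)e)^2\big]^{-\ell/2-i}
\chi_Q\,G(\zeta)(1+\zeta\psi_e)\,dz .
\]
As in the last proof, the bracket avoids $(-\infty,0]$ and has modulus at least
$c|z|^2$. This gives the extension and the first two bounds. For the third, use
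the deformation belonging to $Q'$ for both functions, and apply the last
assertion of Lemma~\ref{holo}. Outside the deformed region, $g_Q$ and $g_{Q'}$
are already $O(\|\cF(v)\|)$. \qed

\section{Blow-up Limits near the Axis}\label{sblow}

Let $v$ be small in $\cX(Q_1)$, and let $E(v,Q_1)\le A$, with $A$ small. Write
\[
\tilde u=u_v,\quad w=u-\tilde u,\quad d=\dist(\cdot,\Gamma_v),\quad
\mathcal E=\Delta\tilde u-\frac1{\tilde u},\quad
\mathfrak e=|\nabla w|^2+\frac{w^2}{u\tilde u}.
\]
At $r=0$, $\cF(v)$ is an ordinary differential expression in $h_r(0,\cdot,y)$,
with parameter $\nabla b$. Its linearization $\pa_\theta^2+2$ is invertible, and
the distance to the tangent plane of $\Gamma_v$ gives an exact zero. So
$h_r(0,\cdot,y)$ is within $CA$ of that zero, in $C^1_y(H^3_\theta)$. It follows
that $d/r-1$ and its derivatives by $r\pa_r$, $\pa_\theta$ and $\pa_y$ are
$O(A+r^{1/2})$. A $C^1$ vector field $Z$ tangent to $\Gamma_v$ is a bounded
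combination of these three fields. Hence
\begin{equation}\label{background}
\begin{gathered}
|\log(\tilde u/d)|+|Z\log(\tilde u/d)|\le C(A+d^{1/2}),\\
|\mathcal E|\le CA/d,\qquad\|Z\mathcal E\|_{L^2(\sigma<d<2\sigma)}\le CA .
\end{gathered}
\end{equation}
In this section $(x,y)$ are Fermi coordinates about $\Gamma_v$. Thus $d=|x|$, and
the metric is $dx^2+g_{\Gamma_v}(y)+O(d)$.

\begin{lemma}\label{noconc}
For $0<\beta<1$, if $\|v\|_\cX$ and $A$ are small enough, then on interior
regions
\[
\int_{\{d<\sigma\}}w^2\le C\sigma^{2-\beta}A^2,\qquad
\int d^\beta\mathfrak e\le CA^2,\qquad\int\mathfrak e\le CA^{2-\beta}.
\]
\end{lemma}

\Pf
On a ball $B$ of radius $\sigma/4$ centered where $d=\sigma$, we have
\begin{equation}\label{cacc}
\int_B\mathfrak e\le C\sigma^{-2}\int_{2B}w^2+CA^2\sigma^n .
\end{equation}
If $u\ge\tilde u/2$ on $\frac32B$, this is Caccioppoli's inequality. Otherwise
the Lipschitz bound gives $\int_{2B}w^2\ge c\sigma^{n+2}$, and we use
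\eqref{mass}. In particular $\|d\nabla w\|_2\le CA$. Since
$\nabla_y=T+O(d)\nabla$, also $\|\nabla_yw\|_2\le CA$.

On an interior tube $\{|x|<\sigma_0,\ |y|<\rho_0\}$ put
\[
m(\sigma,y)=\sigma^{-2}\int_{|x|<\sigma}w^2\,dx,\qquad
M=\max_{\sigma\le\sigma_0}\ \sigma^\beta\int m(\sigma,y)(\rho_0-|y|)^2dy .
\]
If the first estimate fails, there is a sequence with $\|v\|,A\to0$ and
$M/A^2\to\infty$. The maximizing $\sigma$ tends to zero. Let
$Y(y)=A^2+\int|\nabla_yw|^2dx$, let $\langle\cdot\rangle_\rho$ be the average
over $B_\rho(y_0)$, and let $R\to\infty$ slowly. There is a point $y_0$ with
$\rho_0-|y_0|\ge2R\sigma$ such that
$\mathfrak m^2=\langle m(\sigma,\cdot)\rangle_\sigma$ satisfies
\[
\sum_{2^{|k|}\le R}2^{\beta k-\beta|k|/2}\langle m(2^k\sigma,\cdot)\rangle_\sigma
+\frac M{A^2}\langle Y\rangle_{R\sigma}\le C\mathfrak m^2 .
\]
Indeed, integrate over such $y_0$ with the weight $(\rho_0-|y_0|)^2$. The left
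side gives at most $CM\sigma^{-\beta}$, while $\mathfrak m^2$ gives at least
$cM\sigma^{-\beta}-CR^2A^2$.

Let $\hat w(X)=w((0,y_0)+\sigma X)/\mathfrak m$. Then $\nabla_y\hat w\to0$ in
$L^2_{loc}$, and $A/\mathfrak m\to0$. The mean square of $\hat w$ over
$\{|x|<\rho,\ |y|<1\}$ is a fixed positive number for $\rho=1$. It is
$O(\rho^{-\beta/2})$ for large $\rho$ and $O(\rho^{-3\beta/2})$ for small $\rho$.
There are three cases.

If $\mathfrak m/\sigma\to\infty$, the Lipschitz bound makes $\hat w$ converge to a
nonzero constant, contrary to the decay. If $\mathfrak m/\sigma$ has a finite
positive limit, the rescalings of $u$ converge to a solution on $\R^2$ which
contradicts Lemma~\ref{plane}. If $\mathfrak m/\sigma\to0$, then $\hat w$
converges off the axis to a solution of $L\hat w=0$ on $\R^2\setminus\{0\}$. The
bound for small $\rho$ shows that it is nonzero. But none of the modes
$r^{\pm i}$, $1$, $\log r$, or $r^{\pm\nu}$ with $\nu\ge\sqrt3$, obeys both
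bounds.

This proves the first estimate. The second follows from it, with $\beta/2$, and
\eqref{cacc}. For the third, use the second on $\{d>A\}$. On $\{d<A\}$ use
$\mathfrak e\le C+\tilde u/u+|w|/\tilde u$, together with \eqref{mass} and the
first estimate. \qed

\medskip
A {\em blow-up sequence} on a box $Q$ consists of $\Lambda$-Lipschitz solutions
$u_j$, functions $v_j\to0$ in $\cX(Q)$, and numbers $A_j\to0$, with
$E(v_j,Q)\le CA_j$. Along a subsequence, $\cF(v_j)/A_j\rightharpoonup S$ in
$\cY$. Also $w_j/A_j$ converges in $L^2_{loc}$, and in $C^1_{loc}$ off the axis,
to a function which we again call $w$, and
\[
A_j^{-2}\nabla_yw_j\otimes\nabla_yw_j\,dX\rightharpoonup
\nabla_yw\otimes\nabla_yw\,dX+2\pi\mu .
\]
Here $\mu$ is a nonnegative matrix valued measure on the axis. We have $rLw=S$.
A subscript $0$ denotes the mean over $\theta$, and a subscript $h$ denotes
mollification in $y$.

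\begin{lemma}\label{limit}
There is a complex valued $a\in L^2_{loc}(\R^\ell)$, the {\em amplitude}, such
that $w_h-\re(a_hr^i)\in\cX_{loc}$. If $a=0$, then $w\in\cX_{loc}$. As $h\to0$,
\begin{equation}\label{spiral}
\im(\bar a_h\nabla a_h)\longrightarrow-\nabla\varpi-2\dv\mu,\qquad
\varpi:=\tfrac12|a|^2+\tr\mu,
\end{equation}
in the sense of distributions. All local bounds depend only on the bound for
$E(v_j,Q)/A_j$.
\end{lemma}

\Pf
Each Fourier mode of $w_h$ solves an ordinary differential equation in $r$. As in
Lemma~\ref{ode}, it is an element of $\cX_{loc}$ plus singular homogeneous
solutions. The solutions $r^{-\nu}$ with $\nu\ge\sqrt3$ are not in $L^2$.

To exclude $\log r$ in the first mode, take $Z$ normal to the axis in
\eqref{stat}. Subtract the corresponding identity for $\tilde u$, which contains
the extra term $\mathcal E\,Z\tilde u$, and divide by $A_j$. The integrands are
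bounded by $C(|\nabla w_j|+|w_j|/d+\mathfrak e+A_j/d)/A_j$. By
Lemma~\ref{noconc} they are uniformly integrable, so $w$ satisfies the linearized
identity. For $w=f(r,y)\cos\theta$ and $Z=\pa_{x_1}$, the flux of the linearized
identity through the circle of radius $r$ is $-\pi rf_r$. It must vanish as
$r\to0$, so there is no logarithm.

Only $r^{\pm i}$ remain, and they define $a$ as a distribution. The other modes
are summed by Lemma~\ref{linear}(1), which also gives the assertion about $a=0$.
For $V=(w_0)_h$ and a cutoff $\phi(y)$, the equation gives
\begin{multline}\label{ham}
\frac d{dr}\int\phi^2\big(r^2V_r^2+V^2-r^2|\nabla_yV|^2\big)dy\\
=\int2\phi^2rV_r(S_0)_h-2\phi^2r|\nabla_yV|^2+4r^2\phi V_r\nabla\phi\cdot\nabla_yV\,dy .
\end{multline}
The integral on the left tends to $\int\phi^2|a_h|^2$ as $r\to0$. Hence
$a\in L^2_{loc}$.

To prove \eqref{spiral}, return to the sequence and drop the index $j$. Let
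\[
q=\tfrac12|\nabla w|^2+\log(u/\tilde u)-w/\tilde u ,
\]
so that $|q|\le\mathfrak e$. Multiply the equation for $w$ by $Zw$, with $Z$
tangent to $\Gamma_v$, and by $\phi w$. Integrating by parts as in
Section~\ref{sbasic}, we get
\begin{gather}
\int q\dv Z-\nabla Z(\nabla w,\nabla w)+\frac{Z\tilde u}{\tilde u}\,
\frac{w^2}{u\tilde u}+\mathcal E\,Zw=0,\label{inner}\\
\int\phi\Big(|\nabla w|^2-\frac{w^2}{u\tilde u}\Big)+w\nabla w\cdot\nabla\phi
-\mathcal E\phi w=0 .\label{outer}
\end{gather}
Given a field $\xi(y)$ on the axis, take $\phi=-\frac12\dv_{\Gamma_v}\xi$ and
$Z=\xi+\phi\,x\cdot\nabla_x$. Multiply both by a fixed cutoff in $d$, and add the
two identities. Near the axis $\dv Z=O(d)$ and $Zd=\phi d$. By
\eqref{background}, the integrand there, apart from the terms containing
$\mathcal E$, is
\[
-\nabla\xi(\nabla_yw,\nabla_yw)+\phi|\nabla_yw|^2+(w-rw_r)\nabla\phi\cdot\nabla_yw
+O\big((A+d^{1/2})\mathfrak e\big).
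\]
Divide by $A^2$. By Lemma~\ref{noconc}, only the first two terms can concentrate
on the axis. The terms containing $\mathcal E$ do not, as one sees by moving $Z$
off $w$ and using \eqref{background}. In the limit,
\begin{equation}\label{limid}
\mathcal I(w,S)+2\pi\big\langle\dv\mu+\tfrac12\nabla\tr\mu,\ \xi\big\rangle=0 .
\end{equation}
Here $\mathcal I$ is the sum of \eqref{inner} and \eqref{outer}, with $u$ and
$\tilde u$ replaced by $r$, with $q=\frac12(|\nabla w|^2-w^2/r^2)$, and with
$\mathcal E=-S/r$. It converges absolutely, and
$\mathcal I(w_h,S_h)\to\mathcal I(w,S)$.

The integrand of $\mathcal I$ is the divergence of
$qZ-(Zw)\nabla w+\phi w\nabla w$. For $w_h$ we compute the flux through
$\{r=\sigma\}$ and let $\sigma\to0$. The part of $w_h$ in $\cX$ contributes
nothing after integration in $\theta$. The terms containing $\sigma^{2i}$ add up
to the divergence of $\frac14\im(a_h^2\sigma^{2i})\xi$. What remains is
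\[
\mathcal I(w_h,S_h)=\pi\int\xi\cdot\im(\bar a_h\nabla a_h)+\phi|a_h|^2\,dy .
\]
With \eqref{limid}, this is \eqref{spiral}. \qed

\medskip
We call the limit {\em regular} if $a=0$ and $\mu=0$. If $v_j$ is replaced by
$v_j+A_j\delta_j$, where $\delta_j\rightharpoonup\delta$ in $\cX$, then
\eqref{pointwise} shows that
\begin{equation}\label{change}
(w,S,a,\mu)\quad\text{is replaced by}\quad(w+\delta,\ S+rL\delta,\ a,\ \mu).
\end{equation}

\section{Liouville Theorems for the Amplitude}\label{sliou}

Let $V=V(r,y)$ solve $LV=0$ off the axis in a ball about the origin, with $V$ and
$\nabla_yV$ in $L^2$. Suppose that its amplitude $a$ and a measure $\mu\ge0$
satisfy \eqref{spiral}. Write $\rho=|X|=e^t$, $\tilde V=V/\rho$ and
$\oint=\frac1{2\pi}\int_{S^{n-1}}$, and set
\[
H=\oint\tilde V^2,\qquad\Pi=\rho^{-n}\varpi(B_\rho),\qquad W=\tfrac12H'-\Pi .
\]
Primes denote derivatives in $t$.

\begin{lemma}\label{frequency}
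$W$ is nondecreasing. If $W(-\infty)\ge0$, then $V=0$ and $\mu=0$.
\end{lemma}

\Pf
First let $V$ be smooth in $y$. On the sphere,
$\tilde V_{tt}+n\tilde V_t+\mathcal L\tilde V=0$, with $\mathcal L$ formally
symmetric. So $G=\frac12H''-2\oint\tilde V_t^2$ satisfies
$G'+nG=\oint(\tilde V_t\mathcal L\tilde V-\tilde V\mathcal L\tilde V_t)$. This is
a boundary term on the axis, where the amplitude of $\tilde V$ is
$a\rho^{i-1}$. Evaluating it and integrating in $t$, we find
\[
\rho^nG=-\int_{|y|<\rho}\big(y\cdot\im(\bar a\nabla a)+|a|^2\big)\,dy .
\]
In general, apply this to $V_h$ and use \eqref{spiral}. Let $\mu_{\rm rad}$ be the
radial component of $\mu$. Then, as distributions,
\[
W'=2\oint\tilde V_t^2+2\rho^{-n}\frac d{dt}\mu_{\rm rad}(B_\rho)
\ge2\oint\tilde V_t^2 .
\]

Now let $W\ge0$, so that $H'\ge0$. If $V=0$, then $\Pi=0$ and we are done.
Otherwise $H>0$ everywhere, by analyticity off the axis. By the Cauchy--Schwarz
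inequality,
\begin{equation}\label{strict}
\Big(\frac WH\Big)'\ge\frac{2(W+\Pi)^2-2W(W+\Pi)}{H^2}\ge2\Big(\frac\Pi H\Big)^2 .
\end{equation}
Thus $W/H$ is bounded, and $\Pi/H$ is square integrable, near $-\infty$. Since
$H'/H=2(W+\Pi)/H$, the functions $V(\rho X)/(\rho\sqrt H)$ are bounded in
$L^2(B_2)$ as $\rho\to0$, and bounded below in $L^2(B_1)$. Their amplitudes tend
to zero in $L^2$. By \eqref{ham} and Caccioppoli's inequality, on interior
regions
\[
\|\nabla_yV\|_2+\sup_\sigma\sigma^{-1}\|V\|_{L^2(r<\sigma)}\le C(\|a\|_2+\|V\|_2).
\]
So a subsequence converges to a solution $V^*\ne0$ with zero amplitude. It lies
in $\cX_{loc}$, and it is analytic in $y$ by the linear case of
Lemma~\ref{holo}. It satisfies
\[
V^*(r,y)=-\int_0^r\sin\log(r/\tilde r)\,\Delta_yV^*(\tilde r,y)\,\tilde r\,d\tilde r .
\]
Iteration gives $|V^*|\le r^{2k}4^{-k}(k!)^{-2}\sup|\Delta_y^kV^*|$. For small $r$
this tends to zero as $k\to\infty$. Hence $V^*=0$, a contradiction. \qed

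\medskip
By \eqref{ham} we also have $\|a\|_2\le C(\|\nabla_yV\|_2+\|V\|_2)$ on interior
regions. So the hypothesis $W(-\infty)\ge0$ holds whenever
\begin{equation}\label{small}
\rho^{-n}\Big(\int_{B_\rho}\big(\rho^{-2}V^2+|\nabla_yV|^2\big)
+\tr\mu(B_\rho)\Big)\to0 .
\end{equation}
We first use the lemma in a blow-up argument like that of \cite{S1}. Note that
$D(0,Q)$ measures the distance from $u$ to $|x|$.

\begin{corollary}\label{decay}
If $\Theta(0)\ge\Theta_0$ and $\eps=D(0,Q_1)$ is small, then after a rotation
$D(0,Q_\rho)\le C\eps\rho^{1/4}$ for all $\rho\le\frac12$.
\end{corollary}

\Pf
Take a blow-up sequence of such solutions, with $v_j=0$ and $A_j=D(0,Q_1)$. Let
$p_j=u_j/r-r/u_j-2\log(u_j/r)$. By \eqref{outer},
\[
2(W_{u_j}(\rho)-\Theta_0)=\rho^{-n}\int_{\pa B_\rho}w_j\Big(\pa_\rho w_j-\frac{w_j}\rho\Big)
-\rho^{-n}\int_{B_\rho}p_j .
\]
By \eqref{inner} with $Z=\phi\,x\cdot\nabla_x$,
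\[
\int\phi p_j=\int\phi|\nabla_yw_j|^2+r\phi_rq_j-r\,\pa_rw_j\,\nabla\phi\cdot\nabla w_j .
\]
Pass to the limit as in Lemma~\ref{limit}. The flux is now
$\pi\int\phi|a|^2$, so $p_j/A_j^2\to2\pi\varpi$ as distributions. Put $V=w_0$ and
$w^\perp=w-V\in\cX_{loc}$. Since $W_{u_j}\ge\Theta_0$,
\[
2\pi W+\rho^{-n}\int_{\pa B_\rho}w^\perp\Big(\pa_\rho w^\perp-\frac{w^\perp}\rho\Big)\ge0 .
\]
The equation at $r=0$ gives $w_r^\perp=0$ there. So by \eqref{holder},
$w^\perp=(c+By)\cdot e_\theta$, up to an error $O(\rho^{1/2})$ in $\cX(Q_\rho)$.
If $c\ne0$, the second term above tends to $-\infty$ as $\rho\to0$, while $W$ is
bounded above. So $c=0$, and the second term tends to zero.
Lemma~\ref{frequency} gives $V=0$ and $\mu=0$.

The term $By\cdot e_\theta$ is removed by a rotation of size $O(A_j)$. After it,
$D(0,Q_\rho)\le(C\rho^{1/2}+o(1))A_j$. So for a fixed small $\rho$, and all small
$\eps$, a rotation of size $C\eps$ achieves $D(0,Q_\rho)\le\rho^{1/4}\eps$. Now
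iterate. \qed

\medskip
The next lemma transfers this to a curved axis.

\begin{lemma}\label{center}
Consider a blow-up sequence on $Q_R$ for which $D(0,Q_\rho)\le o(1)\rho^{1/4}$,
uniformly for $\rho\le R$. Suppose that $S_0=rL\delta$ in $B_R$, for some
$\delta=\delta(z)\in\cX_{loc}$. Then the limit is regular in $B_R$.
\end{lemma}

\Pf
Let $l_j$ be the Taylor polynomial of $v_j$ in $z$ at $z=0$, of degree one. Put
$v_j^*=v_j-l_j$ and $A_j^*=A_j+\|l_j\|_\cX$. Then $\cF(v_j^*)$ vanishes at $z=0$.
By \eqref{holder} and Lemma~\ref{compare},
\[
\|\cF(v_j^*)\|_{\cY(Q_\rho)}\le CA_j^*\rho^{1/2},\qquad
D(v_j^*,Q_\rho)\le o(1)\rho^{1/4}.
\]
We claim that
\begin{equation}\label{eighth}
D(v_j^*,Q_\rho)\le CA_j^*\rho^{1/8}\qquad(\rho\le R/2).
\end{equation}
If not, blow up at a radius $\rho_j\to0$ which maximizes
$\rho^{-1/8}D(v_j^*,Q_\rho)$, normalizing by $D(v_j^*,Q_{\rho_j})$. The limit is
defined on all of $\R^n$, has $S=0$, and has scaled size $O(\rho^{1/8})$ on every
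$Q_\rho$. By Lemma~\ref{frequency} and \eqref{small} it is regular. Hence it is
nonzero, and $\|w\|_{\cX(Q_\rho)}\le C\rho^{1/8}$ for all $\rho$. By
\eqref{holder} on large boxes, $Jw$ does not depend on $z$. Letting $\rho\to0$
gives $w=0$, a contradiction.

Next, $A_j^*\le CA_j$. Indeed, by the discussion preceding \eqref{background},
\[
l_j=(b_j(0)+\nabla b_j(0)y)\cdot e_\theta+O(A_j+|\nabla b_j(0)|^2).
\]
If $A_j^*/A_j\to\infty$, then by \eqref{change} the limit for $v_j^*$, normalized
by $A_j^*$, is a nonzero function $(c+By)\cdot e_\theta$. This contradicts
\eqref{eighth}.

By \eqref{change} we may now assume that $v_j=v_j^*$. Then
$2\delta_r(0)=S_0(0)=0$, so $\|\delta\|_{\cX(Q_\rho)}=O(\rho^{1/2})$. By
\eqref{eighth}, $V=w_0-\delta$ satisfies \eqref{small}, and
Lemma~\ref{frequency} applies. \qed

\medskip
Away from the origin we need a version for exponential growth. We write
$y=(y_1,y')$ and $\zeta=\zeta'+i\zeta''$.

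\begin{lemma}\label{exponential}
Consider a blow-up limit on all of $\R^n$. Suppose that $w$ and $S$ are supported
in $\{r\le C\}$, and that $\limsup E(v_j,Q_1(y))/A_j\le Ce^{y_1}$. Suppose also
that for all $K$ and $y'$ the function
\[
f_K(y_1,y')=\cK[1_{\{y_1<K\}}S_0](y_1,y')
\]
extends holomorphically in $y_1$ to $\{\zeta'+|\zeta''|/4<K-C\}$, with
$|f_K|\le C(1+|\zeta''|)e^K$. Then the limit is regular.
\end{lemma}

\Pf
In our application $w$ and $S$ are supported in $\{r<1\}$; in general the bound
on $E$ is to be read on boxes containing the support. The function
$\alpha=e^{-y_1}a$ is uniformly locally in $L^2$. Let
$\tau(\xi)=(|\xi|^2-1-2i\xi_1)^{1/2}$, with $\re\tau>0$ for $\xi_1\ne0$, and let
$\mathsf D=-i\nabla_y$. We first show that, for a constant $c$ of modulus one,
\begin{equation}\label{relation}
\bar\alpha=m(\mathsf D)\alpha\quad\text{at frequencies }|\xi_1|>\tfrac14,\qquad
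m=c\,\tau^{-2i}.
\end{equation}

Convolve $e^{-y_1}S_0$ with a Schwartz function whose spectrum is compact in
$\{\xi_1>\frac14\}$. (The case $\xi_1<-\frac14$ is symmetric.) The hypothesis on
$f_K$ is preserved. Now $S_0$ is entire in $y_1$, and it decays exponentially as
$\im y_1\to+\infty$. Add to the integral defining $f_K$ the integral over the
vertical ray from $K$ to $K+i\infty$. By Cauchy's theorem the sum $f$ is
independent of $K$, so it is entire in $y_1$. Choosing
$K=\zeta'+|\zeta''|/4+C'$ gives
\[
|f(\zeta,y')|\le C(1+|\zeta''|)^Ce^{\zeta'+|\zeta''|/4}.
\]
By the Paley--Wiener theorem, $e^{-y_1}f$ has spectrum in
$\{|\xi_1|\le\frac14\}$. On the other hand, the Fourier transform of $\cK$ in $y$
is a nonzero multiple of $|\xi|^iK_i(r|\xi|)$, and the bent contour continues it
to $\xi-ie_1$. So $e^{-y_1}f$ is a multiple of
\[
\tau(\mathsf D)^i\int K_i(r\tau(\mathsf D))\,e^{-y_1}S_0\,dr ,
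\]
which has spectrum in $\{\xi_1>\frac14\}$. Therefore this integral vanishes. We
have $S_0=rLw_0$, and $2K_i(r)=\Gamma(i)(r/2)^{-i}+\Gamma(-i)(r/2)^i+O(r^2)$. So
Green's formula identifies the integral with a multiple of
$\Gamma(i)(\tau/2)^{-i}\alpha-\Gamma(-i)(\tau/2)^i\bar\alpha$. This proves
\eqref{relation}. Note that $|m|^2=e^{4\arg\tau}$, so that
\begin{equation}\label{sign}
\xi_1(1-|m|^2)\ge0 .
\end{equation}

Cut $m$ off smoothly in $\xi_1$, leaving it unchanged for $|\xi_1|\ge\frac13$.
Choose a smooth odd function $p(\xi_1)$, with the sign of $\xi_1$, which vanishes
for $|\xi_1|\le\frac25$, equals $\xi_1$ for $|\xi_1|\ge1$, and has
$|p-\xi_1|\le\frac12$. Let $\chi=(1+|y/T|^2)^{-\ell}$, with $T$ large. All
derivatives of $p$ are bounded, and all derivatives of $m$ are
$O((1+|\xi_1|)^{-1})$. By the Calder\'on--Vaillancourt theorem, the commutators
with $\chi$ in the next computation contribute $O(T^{-1})\|\chi\alpha\|_2^2$. We
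apply it to $\alpha=e^{-y_1}a_h$, which also satisfies \eqref{relation}. Since
$p$ is odd,
\begin{align*}
2\re\langle\chi^2\alpha,p(\mathsf D)\alpha\rangle
&=\re\langle\chi^2\alpha,p(\mathsf D)\alpha\rangle
-\re\langle\chi^2\bar\alpha,p(\mathsf D)\bar\alpha\rangle\\
&=\big\langle\chi\alpha,\big(p(1-|m|^2)\big)(\mathsf D)\chi\alpha\big\rangle
+O(T^{-1})\|\chi\alpha\|_2^2 .
\end{align*}
By \eqref{sign} and the choice of $p$, it follows that
\[
\int\chi^2e^{-2y_1}\im(\bar a_h\pa_1a_h)\ge
-\Big(\frac12+\frac CT\Big)\int\chi^2e^{-2y_1}|a_h|^2 .
\]
Now test \eqref{spiral} with $\chi^2e^{-2y_1}e_1$, which the uniform local bounds
allow. As $h\to0$, the left side tends to a limit which is at most
$-(2-C/T)\int\chi^2e^{-2y_1}d\varpi$. Since $\frac12|a|^2\le\varpi$, this forces
$\varpi=0$ for large $T$. \qed

\section{Growth of the Obstruction}\label{sgrowth}

Fix $\gamma=1/128$. For large $\lambda$ and $0<t\le1$, define a length and a
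weight by
\[
s(\rho)=\frac{(\lambda^{-1/\gamma}+\rho)^{1-\gamma}}{100\lambda},\qquad
\omega(\rho)=e^{\lambda(\rho^\gamma-t)} .
\]
We write $s(y)$ and $\omega(y)$ for their values at $|y|$. The function $s$ has
Lipschitz constant $1/100$. Both $s$ and $\omega$ change by bounded factors over
distances $O(s)$. We say that $v\in\cX(Q_2)$ {\em fits $u$ at $y$ with error
$\omega$} if
\begin{gather*}
u(\cdot,y)=u_v(\cdot,y)\quad\text{where }s(y)\le u_v<2,\\
s(y)\,E(v,Q_{2s(y)}(y))\le\omega .
\end{gather*}
In this section we assume, with $\eps$ small, that
\begin{equation}\label{H}
\begin{gathered}
\|v\|_{\cX(Q_2)}\le\eps,\qquad D(0,Q_\rho)\le\eps\rho^{1/4}\ \text{ for }\rho\le4,\\
v\text{ fits $u$ with error $\omega(y)$ for }|y|\le t^{1/\gamma}+\lambda^{-1/2}.
\end{gathered}
\end{equation}

Consider a complex line $y_0+\zeta e$, with $y_0\perp e$. We allow $\kappa=8$ for
every line, and also $\kappa=\frac14$ when $y_0=0$. Put
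\[
n_\zeta=(|y_0|^2+|\zeta|^2)^{1/2},\qquad R(\zeta)=n_\zeta+\kappa|\zeta''|,\qquad
s=s(n_\zeta).
\]
Let $c_\zeta=\operatorname{sgn}(\zeta')(|\zeta'|-2|\zeta''|/\kappa)_+$, and let
$Q(\zeta)$ be the box with center $y_0+c_\zeta e$ and radius
$(1+\eta)|\zeta-c_\zeta|+s$. In both cases,
\[
|\zeta-c_\zeta|\le9|\zeta''|,\qquad
|y_0+c_\zeta e|+|\zeta-c_\zeta|\le n_\zeta+\kappa|\zeta''|/4 .
\]
So we can fix $\eta$ and $\eta'$ small enough for the following to hold. All the
boxes $Q(\tilde\zeta)^+$ with $|\tilde\zeta-\zeta|\le\eta'(|\zeta''|+s)$ lie in one
box $\hat Q$, of comparable radius $\hat\rho$, and
$|y|\le n_\zeta+\kappa|\zeta''|/2+Cs$ on $\hat Q^+$.

Let $R(\zeta)^\gamma\le t$. Since $\cF(v)=0$ for $r\ge s(y)$, we may sum the
bounds \eqref{H} over boxes of size $s(y)$. This gives
\begin{equation}\label{residual}
\begin{aligned}
\hat\rho\,\|\cF(v)\|_{\cY(\hat Q^+)}
&\le C\sup_{\hat Q^+}\big(1+\hat\rho/s(y)\big)^C\omega(y)\\
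&\le C(1+|\zeta''|/s)^Ce^{-c|\zeta''|/s}\omega(R(\zeta))\le C\omega(R(\zeta)).
\end{aligned}
\end{equation}
Here we used that $s^{-C}\omega$ is increasing up to a constant factor. The nearly
sharp radius in Lemma~\ref{holo} is needed for this estimate.

\begin{lemma}\label{PL}
For $k=0,1,2$ and $R(\zeta)^\gamma\le t$,
\[
|f^k_{Q(\zeta)}(y_0+\zeta e)|\le C\,\Omega(\zeta),\qquad
\Omega=s^{-k}(1+|\zeta''|/s)\,\omega(R),
\]
with $C$ independent of $\lambda$ and $t$.
\end{lemma}

\Pf
We first check that $R^\gamma$ is superharmonic for $\zeta''>0$. If $\kappa=8$,
then $R\Delta R\le18$ and $|\nabla R|^2\ge64$. If $\kappa=\frac14$, then
$R=|\zeta|e^{p(\vartheta)}$, where $\vartheta=\arg\zeta$ and
$p=\log(1+\kappa\sin\vartheta)$, and
\[
p''+\gamma(1+p'^2)\le-\kappa^2/4+2\gamma=0 .
\]
Next, $\log s$ is subharmonic. So $\phi=\log(|\zeta''|/s)$ has
$\Delta\phi\le-|\zeta''|^{-2}$ and $|\nabla\phi|\le2/|\zeta''|$. Hence
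\begin{equation}\label{super}
\Delta\log\Omega\le\Delta\log(1+e^\phi)\le-\tfrac12|\zeta''|^{-2}
\qquad\text{where }|\zeta''|\ge32s .
\end{equation}

Let $M$ be the best constant in the lemma. It is finite. Choose $\zeta_0$ where it
is nearly attained.

Suppose $|\zeta_0''|\ge64s$. On the disc of radius $\eta'|\zeta_0''|$ about
$\zeta_0$, the holomorphic function $f^k_{Q(\zeta_0)}$ is bounded by
$(M+C)\Omega$. Where $R^\gamma\le t$, this follows from \eqref{residual} and the
comparison in Lemma~\ref{obstruction}. Elsewhere $\omega\ge1$, and the first bound
of that lemma suffices. The mean value inequality for $\log|f^k|$ and
\eqref{super} give $M\le e^{-c}(M+C)$.

Suppose $|\zeta_0''|<64s$. Use instead the box of radius $128s$ centered at
$y_0+\zeta_0'e$. In the same way, its function $f^k$ is bounded by
$C(M+1)\Omega(\zeta_0)$ on its disc. On the real diameter it is bounded by
$C\Omega(\zeta_0)$. The two constants theorem gives $M\le C(M+1)^{1-c}$. In either
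case $M\le C$. \qed

\medskip
We can now improve the approximation locally.

\begin{lemma}\label{improve}
There is $C_0$ such that for each $\vartheta>0$ the following holds, if $\eps$ is
small and $\lambda$ is large. Assume \eqref{H}, let
$\omega(y)\le\lambda^{-2/\gamma}$, and put $A=\omega(y)/s(y)$ and
$Q=Q_{10s(y)}(y)$. Then there is $v'\in\cX(Q)$ with
\[
\|v'-v\|_{\cX(Q)}\le C_0A,\qquad E(v',Q)\le\vartheta A .
\]
\end{lemma}

\Pf
Take any sequence of such data with $\eps_j\to0$ and $\lambda_j\to\infty$. Then
$A_j\to0$. Take $100s(y_j)/\gamma$ as the unit of length. If
$\lambda_j|y_j|^\gamma$ is bounded, rescale about the origin. Otherwise rescale
about $(b_j(y_j),y_j)$, and rotate $y_j/|y_j|$ to $e_1$. Since
$\omega(y_j)\to0$, we get a blow-up sequence on every box. (In the first case the
rescaled $b_j(0)$ tends to zero, because both $u_{v_j}$ and $|x|$ are close to
$u_j$.)

For a fixed rescaled box $Q'$, write $\bar v_{Q'}=v_j+A_j\delta_j$. Along a
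subsequence $\delta_j\rightharpoonup\delta$, and
$g_{Q'}/A_j\rightharpoonup g=S+rL\delta$. Apply Lemma~\ref{PL} with $\kappa=8$,
together with Lemma~\ref{obstruction}. The Cauchy data of $g_{Q'}/A_j$ at $r=0$
then have uniformly bounded holomorphic extensions, at every point and in every
direction. They are therefore uniformly analytic, and so are the harmonic
functions $g_{Q'}/A_j$, up to $r=0$. In particular,
\begin{equation}\label{strong}
g_{Q'}/A_j\to g\quad\text{strongly in }\cY_{loc}(Q').
\end{equation}
We show that the limit is regular.

{\em Case 1: $\lambda_j|y_j|^\gamma$ is bounded.} Take $Q'=Q_K$, with $K$ large.
The Cauchy data of $g$ are bounded on the discs $\{\zeta e:|\zeta|\le K\}$, for
all $e$. So their Taylor series converge on a complex ball of radius $cK$, and the
same is true of $g=\sum g_k(y)r^k$. The recursion
\[
(k^2+1)\hat\delta_k+\Delta_y\hat\delta_{k-2}=g_{k-1},\qquad
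\hat\delta_0=\hat\delta_{-1}=0,
\]
defines a series $\hat\delta=\sum\hat\delta_kr^k$. By Cauchy's estimates it
converges on $B_{c'K}$, where $rL\hat\delta=g$. Thus
$S_0=rL(\hat\delta-\delta_0)$, and Lemma~\ref{center} applies. As $K$ is
arbitrary, the limit is regular everywhere.

{\em Case 2: $\lambda_j|y_j|^\gamma\to\infty$.} Now $\omega/\omega(y_j)\to e^{y_1}$,
and $w$ and $S$ are supported in $\{r<1\}$. Lines through the original origin
converge to lines parallel to $e_1$. On these we use $\kappa=\frac14$. Fix $y'$
and $\zeta$, and let $Q'$ be the limit of the corresponding boxes $Q(\zeta)$, with
cutoff $\chi$. If $\zeta'+|\zeta''|/4<K-C$, then $Q'^+\subset\{y_1<K\}$. By
\eqref{green},
\[
f_K=\cK[\chi g]+\cK\big[rL(\chi\delta_0)-\chi\,rL\delta_0\big]
+\cK\big[(1_{\{y_1<K\}}-\chi)S_0\big].
\]
Each term is holomorphic on the disc of $Q'$. At $\zeta$, the first is at most
$C(1+|\zeta''|)e^K$, by Lemma~\ref{PL}. The other two integrands vanish on the
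half ball where $\chi=1$, so the kernel is nonsingular on their supports. These
terms are at most $Ce^K$, by \eqref{residual} and the bound $|S|\le Ce^{y_1}$. The
discs have real centers, so the extensions agree. Hence Lemma~\ref{exponential}
applies.

In both cases $w\in\cX_{loc}$ and $\mu=0$. Take $Q'=Q_{20s(y_j)}(y_j)$, and put
\[
v_j'=\bar v_{Q'}-A_j(w+\delta).
\]
Then $\|v_j'-v_j\|_{\cX(Q)}\le C_0A_j$, where $C_0$ comes from
Lemmas~\ref{linear} and \ref{limit}. Since $rL(w+\delta)=g$, \eqref{strong} gives
$\|\cF(v_j')\|_{\cY(Q)}=o(A_j)$. By \eqref{change} the limit for $v_j'$ is zero,
and $\mu=0$, so $D(v_j',Q)=o(A_j)$. The lemma follows by contradiction. \qed

\section{Nonexistence of Gaps}\label{smain}

\noindent{\em Proof of Theorem~\ref{main}}:
We construct functions $v$ which fit $u$ on a fixed ball for larger and larger
$\lambda$.

{\em Step 1: Patching.} Assume \eqref{H}, and let $0<\vartheta'<1$. Take a
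partition of unity $\chi_i(y)$ at the scale $s$, with $\chi_i$ supported in
$B_{s_i}(y_i)$, where $s_i=s(y_i)$. Suppose that at each $y_i$ we have a function
$v_i$ as in Lemma~\ref{improve}. We allow $v_i=v$ if $v$ already satisfies its
conclusion.

If $v_i\ne v$, use a cutoff in $s_i/4<r<s_i/2$ to join $v_i$ to the function
$\hat v$ of Lemma~\ref{compare}(2). This multiplies its error, on a slightly
smaller box, by a constant. Now every $v_i$ equals $v$ for $r\ge s(y)$. Put
$v'=\sum\chi_iv_i$. By Lemma~\ref{compare}(3), neighboring functions $v_i$ differ
in $\cX$ by at most $(C\sigma^{1/2}+C_\sigma\vartheta)A$. Choose first $\sigma$ and
then $\vartheta$ small. By Lemma~\ref{compare}(1), $v'$ fits $u$ with error
$\vartheta'\omega$.

Let $C_1>1$ bound the ratio of values of $\omega$ at distance $20s$. Take it large
enough also to bound $sE(v,Q_{10s}(y))$ in terms of the errors at points within
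that distance of $y$. We fix $\vartheta'=C_1^{-2}$, then $\vartheta$ as above, and
then $\eps$ as in Lemma~\ref{improve}. All values of $\lambda$ below are large.

{\em Step 2: Doubling $\lambda$.} Let $\mathcal P(\lambda,\rho)$ be the statement
that $v$ fits $u$ for $|y|\le\rho$ with the constant error $e^{-\sqrt\lambda}$,
where $s$ is defined using $\lambda$. Let $\frac12\le\rho\le1$, and suppose that
$v$ satisfies $\mathcal P(\lambda/2,\rho)$, with $\|v\|_{\cX(Q_2)}\le\eps/2$. Put
$\delta_\lambda=e^{-\sqrt\lambda/2}$. We claim that we can achieve
$\mathcal P(\lambda,\rho-2\lambda^{-1/3})$ by changing $v$ by at most
$\lambda^C\delta_\lambda$ in $\cX(Q_2)$.

The old and new functions $s$ are comparable. So joining $v$ to $\hat v$ at the
new scale gives a function $v^0$ which fits $u$ with error $\delta_\lambda$ for
$|y|\le\rho_1=\rho-\lambda^{-1/3}$. We now increase $t$ in steps, maintaining two
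conditions:
\begin{equation}\label{invariant}
v\text{ fits $u$ with error $\omega(y)$ for }|y|\le\rho_1,\qquad
v=v^0\text{ where }\omega\ge\delta_\lambda/\vartheta .
\end{equation}
They hold for $v=v^0$ when $e^{-\lambda t}=\delta_\lambda$.

Suppose they hold, and that $t^{1/\gamma}\le\rho_1-\lambda^{-1/2}$. Apply
Lemma~\ref{improve} at those $y_i$ where
$\omega(y_i)<C_1\delta_\lambda/\vartheta$. Near the other points $y_i$ we have
$v=v^0$, whose error is already small enough, and we take $v_i=v$. The function
$v'$ of Step 1 equals $v^0$ where $\omega\ge C_1^2\delta_\lambda/\vartheta$. So it
satisfies \eqref{invariant} with $\vartheta'\omega$ in place of $\omega$. That is,
$t$ has increased by $\lambda^{-1}\log(1/\vartheta')$.

Each step changes $v$ by at most $\lambda^C\delta_\lambda$. After at most
$C\lambda$ steps we have $t^{1/\gamma}>\rho_1-\lambda^{-1/2}$. Then
$\omega\le\exp(-c\lambda^{2/3})$ for $|y|\le\rho-2\lambda^{-1/3}$, which proves
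the claim.

{\em Step 3: The limit.} Choose $\lambda_0$ so large that, summing over
$\lambda=2^k\lambda_0$,
\[
\sum\lambda^C\delta_\lambda\le\eps/4,\qquad\sum2\lambda^{-1/3}\le\tfrac12 .
\]
Uniform closeness of $u$ to $|x|$ implies closeness in $H^1$, by
Section~\ref{sbasic}. So Corollary~\ref{decay} applies. After a rotation and a
fixed dilation, $D(0,Q_\rho)\le\eps'\rho^{1/4}$ for $\rho\le4$, where
$\eps'\le\eps$ is as small as we please. Cutting $\hat v$ off near the axis then
gives a function $v$ satisfying $\mathcal P(\lambda_0,1)$, with
$\|v\|_\cX\le\eps/4$.

Now apply Step 2 repeatedly. The functions converge in $\cX(Q_2)$ to some $v$.
Since $s\to0$, we have $u=u_v$ for $|y|<\frac12$. Hence $\sing u=\Gamma_v$ in this
region, and $\cF(v)=0$. By Lemma~\ref{holo} with $g=0$, the function $b$ extends
holomorphically, with uniform bounds, at every point and in every direction. So
it is analytic. The asymptotic formula for $u$ is \eqref{background} with $A=0$.
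\qed

\section{Hausdorff Dimension of Singular Sets}

\noindent{\em Proof of Theorem~\ref{structure} and Corollary~\ref{cantor}}:
At a cylindrical point $\Theta=\Theta_0$, and a suitable rescaling satisfies the
hypotheses of Theorem~\ref{main}. So near this point $\sing u$ is an analytic
$(n-2)$-manifold. Since $u/d\to1$, all of its points are cylindrical.

By Lemma~\ref{plane}, a blow-up which is invariant in $n-2$ directions is a
rotation of $|x|$. At the remaining singular points, every blow-up is therefore
invariant in at most $n-3$ directions. The monotonicity and compactness in
Section~\ref{sbasic} are the hypotheses of the Federer--Almgren stratification
theorem, in the form given by White \cite{Wh}. It states that the points at which
every blow-up is invariant in at most $k$ directions form a set of dimension at
most $k$, which is countable if $k=0$. This proves the theorem.

The corollary follows, because the manifold of cylindrical points is either empty
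or of dimension exactly $n-2$. \qed

\Rem
The bound $n-3$ is attained by the solution $|X'|/\sqrt2$, where $X'\in\R^3$
consists of the first three coordinates. Our results do not decide whether the
non-cylindrical points can have gaps.

\Rem
We have treated only the model equation, and we have assumed rather than proved
the Lipschitz bound. The strict term in \eqref{strict} comes from the complex
exponents $\pm i$, and every unstable minimal cone with an isolated singularity
also has complex exponents. It is natural to ask whether the no gap hypothesis of
\cite{S1} is automatic for cylinders over unstable quadratic cones.

\end{document}
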